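# Decoupling without loss in every dimension, and observability of Schrödinger equations on tori from measurable sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ℓ² decoupling for positively curved hypersurfaces in $\mathbb R^n$ holds with a scale-independent constant for $2\le p<2n/(n-1)$. This gives Strichartz estimates with no loss on every flat $d$-dimensional torus for $p<2(d+1)/d$, and uniform $L^p$ bounds with $p>2$ for toral eigenfunctions. Combined with a criterion of Burq and Zhu, it proves in all dimensions the conjecture that Schrödinger equations on $\mathbb T^d$ with bounded potentials are observable from every set of positive measure. The main step is a quantitative second microlocalization.

## 1. Introduction

### Previous results

Let $\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$. The equation with real potential $V$ is *observable* from $\Omega\subset\mathbb R\times\mathbb T^d$ if
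$$\|u_0\|_{L^2(\mathbb T^d)}^2\le C\int_\Omega|e^{-it(-\Delta+V)}u_0|^2\,dx\,dt\qquad\text{for all }u_0\in L^2(\mathbb T^d).\tag{1.1}$$
This was conjectured for all bounded $V$ and nonempty open $\Omega$ [BZ1, BBZ, AM]. Burq and Zhu extended the conjecture to all $\Omega$ of positive measure [BZh, Conjecture 1.1].

For open sets, (1.1) was known for Riemann integrable $V$ in all dimensions [AM], for $V\in L^2$ when $d\le2$ [BBZ], and for bounded $V$ when $d=3$ [B4]. For measurable sets, it was known when $d=1$ and for product sets when $d=2$ [BZ2, BZh]. In higher dimensions, [BZh] treats $V$ and $1_\Omega$ in the closed algebra generated by Riemann integrable functions and functions of two variables.

The missing ingredient was a weak form of Bourgain's conjecture [B1] that
$$\|e^{it\Delta}f\|_{L^p([0,1]\times\mathbb T^d)}\le C\|f\|_{L^2},\qquad 2<p<2(d+2)/d.\tag{1.2}$$
For data with frequencies at most $N$, the state of the art is as follows.

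- With a loss $N^\varepsilon$, (1.2) holds for $p\le 2(d+1)/d$ by Bourgain [B3], and in the full range by Bourgain and Demeter [BD].
- For $d=2$ and $p=4$, the loss is $(\log N)^{1/4}$ by Herr and Kwak [HK]. It is at most $(\log N)^{1/2}$ on irrational rectangular tori by Wang and Xiong [WX].
- For $d=1$, the range $p\le4$ is due to Zygmund [Z2], and the full conjecture to Deng, Fan, Guo, Guo and Luo [DFGGL]. Du [Du] proved decoupling with constant loss for the parabola when $p<6$.

For $d\ge2$, to my knowledge, (1.2) was not known for any $p>2$. Even uniform integrability of $|e^{it\Delta}f|^2$ was open [BZh, Conjecture 1.9 and Theorem 1.11]. The same is true of Bourgain's conjectured uniform $L^p$ bounds for eigenfunctions [B2] on tori of dimension at least three. Lewko [L] observed that the first open cases would follow from conjectural finite field restriction estimates.

### New results

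Write $\operatorname{spec}f$ for the support of $\hat f$.

**Theorem A.** Let $S\subset\mathbb R^n$, $n\ge2$, be a compact $C^2$ hypersurface with positive definite second fundamental form. Let $2\le p<2n/(n-1)$ and $B\ge1$. There is $C=C(S,p,B)$ with the following property. If $0<h\le1$, if $\Xi\subset S$ is $h$-separated, and if $f_\omega$ are Schwartz functions with
$$\operatorname{spec}f_\omega\subset\{\zeta:|\zeta-\omega|\le Bh,\ \operatorname{dist}(\zeta,S)\le Bh^2\},$$
then
$$\Big\|\sum_{\omega\in\Xi}f_\omega\Big\|_p\le C\Big(\sum_{\omega\in\Xi}\|f_\omega\|_p^2\Big)^{1/2}.$$

**Theorem B.** Let $\mathbb T$ be any flat torus of dimension $d$.

1. If $2\le p<2(d+1)/d$, then $\|e^{it\Delta}f\|_{L^p([0,1]\times\mathbb T)}\le C_{p,\mathbb T}\|f\|_2$.
2. If $d\ge2$ and $2\le p<2d/(d-1)$, then every Laplace eigenfunction satisfies $\|f\|_p\le C_{p,\mathbb T}\|f\|_2$.

**Theorem C.** Let $d\ge1$, and let $V\in L^s(\mathbb T^d)$ be real, with $2(d+1)<s\le\infty$. Then (1.1) holds for every measurable $\Omega\subset\mathbb R\times\mathbb T^d$ of positive measure.

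Theorem A is new for $n\ge3$. Theorem C settles both observability conjectures.

Take $V=0$, apply Theorem C to eigenfunctions, and use Egorov's theorem. This gives the Cantor–Lebesgue theorem in all dimensions: *if $\sum_{|k|^2=m}c_ke^{ik\cdot x}\to0$ as $m\to\infty$ on a set of positive measure, then $\sum_{|k|^2=m}|c_k|^2\to0$.* This was known for $d\le2$ [Z1] and for open sets [C].

The range $2(d+1)/d\le p<2(d+2)/d$ of (1.2) is not settled here. Theorems A and B use only the classical tools of Section 2. Theorem C also uses the criterion of [BZh], stated in Section 8.

### The idea

Chabu, Fermanian-Kammerer and Macià [CFM] study densities $|u|^2$ of solutions to dispersive equations. Dispersion removes the density away from a critical submanifold of frequency space. A second microlocalization along that submanifold splits the rest into a part at infinity, which vanishes by a further invariance, and a compact part, which has explicit structure.

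Our proof has an analogous splitting, estimated in $L^{p/2}$. For a dispersion relation $\phi$, the Fourier mode $(\tau,\xi)$ of the density has the critical set $\{\tau+\xi\cdot\nabla\phi=0\}$. A minimax lemma selects boundedly many of these sets, and we microlocalize along them at all scales. The part at infinity is small by velocity averaging. If the compact part is large, it supplies a new direction of propagation. Iterating, in the spirit of [AM] and [BG], produces $d+1$ independent directions, which contradicts a Loomis–Whitney inequality.

The averaging step follows [GLPS] and resembles the high lemma of [GMW]. The use of Haar projections in Section 3 is modelled on Müller [M]. Lemma 5.1 is a weak form of results on committee selection [CJMW, JMW].

## 2. Conventions and classical tools

Let $\mathcal S_c$ be the space of functions with $\hat f\in C_c^\infty$. On each Euclidean space fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ on $\{|\cdot|\le1\}$ and to $0$ on $\{|\cdot|\ge2\}$. Put $\varphi=\chi-\chi(2\,\cdot)$. Maximal operators are uncentred, and $\langle f\rangle_E$ is the average of $f$ over $E$.

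We use the Hardy–Littlewood, Mikhlin, Riesz–Thorin and minimax theorems, the Calderón–Zygmund decomposition, and the following facts.

**(LW)** On a product of $k+1$ probability spaces, if $U_i\ge0$ does not depend on the $i$-th variable, then $\int\prod_{i=0}^kU_i^{1/k}\le\prod_{i=0}^k(\int U_i)^{1/k}$. This is the Loomis–Whitney inequality.

**(MT)** The maximal function of a martingale transform with multipliers in $\{0,1\}$ is of weak type $(1,1)$ [Bu]. Martingales also satisfy Doob's $L^2$ maximal inequality.

**(W)** Let $M$ be the maximal operator for the balls of a fixed norm on $\mathbb R^n$. Let $0<a<1<r<\infty$ and $\Phi\in C_c^\infty(\mathbb R^n\setminus0)$. Let $w=(\min_iMh_i)^a$ for finitely many nonzero bounded functions $h_i$. Then
$$\int\Big(M\sum_j\Phi(2^{-j}D)B_j\Big)^rw\le C\int\Big(\sum_j|B_j|^2\Big)^{r/2}w,$$
with $C$ independent of the $h_i$ and $B_j$.

Indeed, $(Mh_i)^a\in A_1$ uniformly [CR], and a minimum of $A_1$ weights is an $A_1$ weight. Then (W) follows from Muckenhoupt's maximal theorem and the dual form of the weighted Littlewood–Paley inequality [K].

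## 3. A Loomis–Whitney inequality for cones

In this section $M$ is the maximal operator over axis-parallel cubes in $\mathbb R^n$. Let $k\ge1$, and let $A_0,\dots,A_k$ partition the coordinates into nonempty sets.

**Proposition 3.1.** Let $1<q<1+1/k$. There are $\delta_*\in(0,1)$ and $C$, depending only on $n,k,q$, such that the following holds. If $\rho_i=f_i+g_i\ge0$, with $f_i,g_i\in\mathcal S_c$ and $\operatorname{spec}f_i\subset\{|\zeta_{A_i}|\le\delta_*|\zeta|\}$, then
$$\int\prod_{i=0}^k(M\rho_i)^{\frac q{k+1}}\le C\sum_{i=0}^k\int\Big(Mg_i\prod_{l\ne i}M\rho_l\Big)^{\frac q{k+1}}.$$

Let $y$ be uniformly distributed in $[0,1]^n$. For $j\ge0$ let $\mathcal Q_j$ be the dyadic grid of side $2^{-j}$ translated by $y$, and let $E_j$ denote averaging over its cubes. For a set $A$ of coordinates, let $E_j^A$ denote averaging over the boxes obtained by halving these cubes in each direction *not* in $A$. Put
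$$\Delta_j^A=E_{j+1}-E_j^A,\qquad Z_J^A=\sum_{0\le j<J}\Delta_j^A,\qquad Z_*^Af=\sup_J|Z_J^Af|.$$
For fixed $y$, $Z^A_J$ is a martingale transform for the filtration $E_0,E_0^A,E_1,E_1^A,\dots$, so (MT) applies. It annihilates functions that do not depend on $z_A$.

**Lemma 3.2.** Let $0<\delta\le1/2$, $f\in\mathcal S_c$ and $\operatorname{spec}f\subset\{\zeta\ne0:|\zeta_A|\le\delta|\zeta|\}$. Then
$$\mathbb E_y|\{Z_*^Af>1\}|\lesssim\delta^{1/3}\|f\|_1.$$

*Proof.* Let $H$ range over the tensor Haar functions on $[0,1)^n$ that have mean zero in some variable of $A$. Put $H_j(z)=2^{jn}H(-2^jz)$. On the cube of $\mathcal Q_j$ with lower corner $c$,
$$\Delta_j^AF=\sum_H(H_j*F)(c)\,H(2^j(\cdot-c)).$$
The corner of the cube containing $z$ is uniformly distributed in $z-2^{-j}[0,1)^n$. Hence
$$\mathbb E_y|\Delta_j^AF(z)|^s\lesssim\sum_H\big\langle|H_j*F|^s\big\rangle_{z-2^{-j}[0,1)^n},\qquad s=1,2.\tag{3.1}$$

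Define $\hat T_l(\zeta)=\varphi(2^{-l}\zeta)\chi(\zeta_A/(\delta2^{l+1}))$. Then $f=T*f$, where $T$ is a finite sum of the $T_l$. Each $\hat T_l$ is a bump function adapted to a box with sides $\delta2^l$ in the directions of $A$ and $2^l$ in the others. Therefore
$$\|T_l\|_1\lesssim1,\qquad\|\nabla_AT_l\|_1\lesssim\delta2^l,\qquad\int|z||T_l|\lesssim\delta^{-1}2^{-l}.$$
Also, $T_l$ is the divergence of a vector field of $L^1$ norm $O(2^{-l})$.

The function $H$ is the derivative of an integrable function in a direction of $A$, and $\nabla H$ is a finite measure. It follows that
$$\|H_j*T_l\|_1\lesssim\min(\delta2^{l-j},2^{j-l}).$$
Put $G_j=H_j*T$. Summing this bound, and using the bounded overlap of the $\hat T_l$, gives
$$\|G_j\|_1\lesssim\delta^{1/2},\qquad\sum_j|\hat G_j|^2\lesssim\delta.\tag{3.2}$$
We also have
$$\|G_j(\cdot-w)-G_j\|_1\lesssim(2^j|w|)^{1/3},\qquad\int(2^j|z|)^{1/3}|G_j|\lesssim\delta^{-1/3}.\tag{3.3}$$
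To check (3.3), scale to $j=0$. Bernstein's inequality bounds the first quantity by $C\sum_l2^{-|l|}\min(1,2^l|w|)$. Hölder's inequality bounds the second by $C\sum_l2^{-2|l|/3}(1+\delta^{-1}2^{-l})^{1/3}$.

Take a Calderón–Zygmund decomposition $f=g+\sum b_Q$ at height $\delta^{-1/2}$, independent of $y$. Then $|\bigcup5Q|\lesssim\delta^{1/2}\|f\|_1$. By Doob's inequality, (3.1) and (3.2),
$$\mathbb E_y\|Z_*^A(T*g)\|_2^2\lesssim\delta\|g\|_2^2\lesssim\delta^{1/2}\|f\|_1.$$
Let $s_j$ be $2^j$ times the side of $Q$. Then (3.1)–(3.3) give
$$\mathbb E_y\|\Delta_j^A(T*b_Q)\|_{L^1((5Q)^c)}\lesssim\min\big(\delta^{1/2},\,s_j^{1/3},\,(\delta s_j)^{-1/3}\big)\|b_Q\|_1.$$
The second bound uses $\int b_Q=0$. The third is needed only for $s_j\ge1$, and then (3.1) involves $G_j*b_Q$ only outside $3Q$.

The sum over $j$ and $Q$ is $O(\delta^{1/2}\log(1/\delta)\|f\|_1)$. Chebyshev's inequality finishes the proof. ∎

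**Lemma 3.3.** Let $0<\delta\le1/6$ and $0<\gamma\le1$. Suppose $h_i=f_i+g_i\ge0$, with $f_i,g_i\in\mathcal S_c$ and
$$\|h_i\|_1\le1,\qquad\|g_i\|_1\le\gamma,\qquad\operatorname{spec}f_i\subset\{|\zeta_{A_i}|\le2+\delta|\zeta|\}.$$
Then, for all $\lambda_0,\dots,\lambda_k>0$,
$$|\{z\in[0,1]^n:1+Mh_i(z)\ge\lambda_i\text{ for all }i\}|\lesssim\prod_i\lambda_i^{-1/k}+\delta^{1/3}+\gamma.$$

*Proof.* Taking real parts, assume that $f_i$ and $g_i$ are real. Put $f_i^{\rm lo}=\chi(\delta D)f_i$ and $f_i^{\rm hi}=f_i-f_i^{\rm lo}$. Both have $L^1$ norm $O(1)$. Lemma 3.2 applies to $f_i^{\rm hi}$ with $3\delta$ in place of $\delta$.

On $\operatorname{spec}f_i^{\rm lo}$ we have $|\zeta_{A_i}|\le4$, so
$$|f_i^{\rm lo}|\le F_i:=C\int|f_i^{\rm lo}|\,dz_{A_i}.$$
The function $F_i$ does not depend on $z_{A_i}$, and has integral $O(1)$ over each unit cube. Put
$$\tilde h_i=1+F_i+f_i^{\rm hi}+g_i\ge1+h_i.$$
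By Lemma 3.2 and (MT), $\mathbb E_y|\{Z_*^{A_i}\tilde h_i>1\}|\lesssim\delta^{1/3}+\gamma$.

Call $J\in\mathcal Q_j$ *bad* if $|Z_{j+1}^{A_i}\tilde h_i|>1$ on a child of $J$, for some $i$. Considering maximal bad cubes, we see that the union of all bad cubes has expected measure $O(\delta^{1/3}+\gamma)$.

Fix $y$. The martingale $1+E_j\tilde h_i-Z_j^{A_i}\tilde h_i$ has increments $(E_j^{A_i}-E_j)\tilde h_i$. Stop it at the first $j$ for which its value is at least $\lambda_i$ or the current cube is bad. Call the stopped martingale $U_{i,j}$. Up to and including the stopping time, $|Z_j^{A_i}\tilde h_i|\le1$, so $U_{i,j}\ge E_j\tilde h_i$. In particular $U_{i,j}\ge0$ for all $j$.

On each $J\in\mathcal Q_j$, the function $U_{i,j+1}$ does not depend on $z_{A_i}$, and its mean is the constant $U_{i,j}$. By (LW) and induction, on each $J_0\in\mathcal Q_0$,
$$\int_{J_0}\prod_iU_{i,j}^{1/k}\le\prod_iU_{i,0}^{1/k}\lesssim1.$$
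Suppose a point lies in no bad cube and has $\sup_jE_j\tilde h_i>\lambda_i$. Then $U_{i,j}\ge\lambda_i$ there for all large $j$. Fatou's lemma therefore gives
$$\mathbb E_y\big|\{z\in[0,1]^n:\sup_jE_j(1+h_i)>\lambda_i\text{ for all }i\}\big|\lesssim\prod_i\lambda_i^{-1/k}+\delta^{1/3}+\gamma.\tag{3.4}$$

Finally, fix $z$ and choose cubes $R_i\ni z$, of side $\ell_i$, with $\langle h_i\rangle_{R_i}\ge Mh_i(z)/2$. Let $N=2n(k+1)$. If $\ell_i>1/N$, then $Mh_i(z)\lesssim1$. Otherwise choose $j\ge0$ with $N\ell_i\le2^{-j}<2N\ell_i$. The probability that $R_i$ is not inside one cube of $\mathcal Q_j$ is at most $n/N$.

So, with probability at least $1/2$, we have $\sup_jE_j(1+h_i)(z)>c(1+Mh_i(z))$ for all $i$. Apply Fubini's theorem and (3.4) with $c\lambda_i$ in place of $\lambda_i$. ∎

*Proof of Proposition 3.1.* We may assume that no $\rho_i$ vanishes identically. Let
$$G=\prod_i(M\rho_i)^{1/(k+1)}\in L^q,\qquad\mathcal B=\bigcup_i\{Mg_i>\gamma M\rho_i\}.$$
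We choose $K,\delta_*,\gamma$ so that
$$|\{G>K\lambda\}\setminus\mathcal B|\le\tfrac12K^{-q}|\{G>\lambda\}|\qquad\text{for all }\lambda>0.\tag{3.5}$$
Integrating in $\lambda$ then gives $\int G^q\le2\int_{\mathcal B}G^q$, which implies the proposition.

Let $I$ be a Whitney cube of the open set $\{G>\lambda\}$. By translation and dilation, assume $I=[0,1]^n$. There is $z_I$ at distance $O(1)$ from $I$ with $G(z_I)\le\lambda$. Put $a_i=M\rho_i(z_I)$.

Fix $\psi\in\mathcal S_c$ with $\psi\ge0$, $\psi\ge1$ on $3I$, and spectrum in the unit ball. For a suitable constant $C_0$, the functions $h_i=\psi\rho_i/(C_0a_i)$ satisfy
$$\|h_i\|_1\le1,\qquad M\rho_i\lesssim a_i(1+Mh_i)\ \text{ on }I.$$
Also $\operatorname{spec}(\psi f_i)\subset\{|\zeta_{A_i}|\le2+\delta_*|\zeta|\}$.

Let $E=(I\cap\{G>K\lambda\})\setminus\mathcal B$. Discard the points where $1+Mh_i>K^2$ for some $i$; they have measure $O(K^{-2})$. If any point of $E$ remains, then $Mg_i\lesssim\gamma K^2a_i$ at that point, and so $\|\psi g_i\|_1\lesssim\gamma K^2a_i$.

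All remaining points satisfy $\prod_i(1+Mh_i)\gtrsim K^{k+1}$. Sort them by the dyadic sizes of the $1+Mh_i$ and apply Lemma 3.3. If $\delta_*$ and $\gamma K^2$ are small, this gives
$$|E|\lesssim K^{-2}+(\log K)^{k+1}\big(K^{-1-1/k}+\delta_*^{1/3}+\gamma K^2\big).$$
Since $q<1+1/k\le2$, we can choose $K$ large, and then $\delta_*,\gamma$ small, so that $|E|\le\frac12K^{-q}|I|$. Summing over $I$ proves (3.5). ∎

## 4. The model problem

From now on $n=d+1$, with variables $(t,x)$ and dual variables $(\tau,\xi)$. Fix $1<q<1+1/d$ and $p=2q$. Parameters $0<\delta\le1/100$ and $0<\varepsilon\le\delta/(200d)$, depending only on $d,q$, will be chosen in Section 7.

Let $\phi\in C^2(\mathbb R^d)$ satisfy $\|\nabla^2\phi-I\|\le\varepsilon$ everywhere, and put $v=\nabla\phi$. Then
$$|v(\xi)-v(\xi')-(\xi-\xi')|\le\varepsilon|\xi-\xi'|.\tag{4.1}$$
Let $X\subset\mathbb R^d$ be finite, nonempty and $1$-separated. A *wave* is a sum $u=\sum_{\nu\in X}u_\nu$ with $u_\nu\in\mathcal S_c$ and
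$$\operatorname{spec}u_\nu\subset\{|\xi-\nu|\le\varepsilon,\ |\tau+\phi(\xi)|\le\varepsilon\}.$$
Its *mass* is $\sum_\nu\|u_\nu\|_p^2$. It is *localized* in a ball if $\xi$ lies in that ball throughout $\operatorname{spec}u$.

Let $\Lambda$ be the least constant such that $\|u\|_p^2\le\Lambda\cdot\operatorname{mass}(u)$ for all waves. Clearly $1\le\Lambda\le\#X$.

**Theorem 4.1.** If $\varepsilon=\varepsilon(d,q)$ is small enough, then $\Lambda\le C(d,q)$.

Implicit constants below never depend on $\phi$, $X$ or $\Lambda$.

Let $u,u'$ be waves localized in $B(c,R)$. The diagonal terms $u_\nu\overline{u'_\nu}$ have spectrum in $\{|\xi|\le2\varepsilon\}$. For $\nu\ne\nu'$,
$$\operatorname{spec}(u_\nu\overline{u'_{\nu'}})\subset\{|\xi|\ge\tfrac12,\ |\tau+v(c)\cdot\xi|\le3R|\xi|\}.\tag{4.2}$$
Indeed, separation gives $1/2\le|\xi|\le2R$. The mean value theorem gives $|\tau+v(c)\cdot\xi|\le2R|\xi|+2\varepsilon$, and $2\varepsilon\le1/8\le R|\xi|$.

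Write $\operatorname{dg}(u)=\sum_\nu|u_\nu|^2$ and $\operatorname{off}(u)=|u|^2-\operatorname{dg}(u)$. For a wave of mass at most $1$,
$$\||u|^2\|_q\le\Lambda,\qquad\|\operatorname{dg}(u)\|_q\le1,\qquad\|\operatorname{off}(u)\|_q\le2\Lambda.\tag{4.3}$$

Let $M_{v,\sigma}$ be the maximal operator for the balls of the norm $\max(\sigma|t|,|x-tv|)$. These operators are conjugate to each other by linear maps. Let $M_x$ be the maximal operator in $x$ alone.

For a grid of cubes $Q\subset\mathbb R^d$ with side $\ell\ge\varepsilon$ and centres $c_Q$, let $\{\psi_Q\}$ be a standard smooth partition of unity with $\operatorname{supp}\psi_Q\subset2Q$. Let $s_Q$ be any symbols supported in $2Q$ with $|\partial^\alpha s_Q|\lesssim_\alpha\ell^{-|\alpha|}$. Given a wave $u$, put $\mu(E)=\sum_{\nu\in E}\|u_\nu\|_p^2$. Then $s_Q(D_x)u$ is a wave, and
$$\operatorname{mass}(s_Q(D_x)u)\lesssim\mu(4Q),\qquad\sum_Q|s_Q(D_x)u|^2\lesssim M_x|u|^2.\tag{4.4}$$

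The first bound is Young's inequality. For the second, which is classical, scale to $\ell=1$. The functions $(1+|y|^2)^d\check s_Q(y)$ have uniformly bounded Fourier transforms supported in the cubes $2Q$. By Plancherel and Cauchy–Schwarz, the sum is at most $C\int|u(t,x-y)|^2(1+|y|^2)^{-2d}dy$.

## 5. Second microlocalization

**Lemma 5.1.** Let $\mu$ be a measure of mass at most $1$ on a finite set $X$. Let $\mathcal F$ be a finite nonempty family of real functions on $X$, and let $0<\eta<1$. There is a nonempty $\mathcal F_0\subset\mathcal F$, with $\#\mathcal F_0\le\lceil3/\eta\rceil^2$, such that
$$\mu\Big\{F<\min_{F'\in\mathcal F_0}F'\Big\}\le\eta\qquad\text{for every }F\in\mathcal F.$$

*Proof.* Let $N=\lceil3/\eta\rceil$. For $S\in\mathcal F^N$, let $L_S$ be the pointwise minimum of its entries. Suppose $F$ and the entries of $S$ are drawn independently from one distribution on $\mathcal F$. By symmetry, $\mathbb P(F(\nu)<L_S(\nu))\le1/(N+1)$ for each $\nu$. By the minimax theorem, there is a random $S$ such that $\mathbb E\,\mu\{F<L_S\}\le1/N$ for every fixed $F$.

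Let $t(\nu)$ be a median of $L_S(\nu)$. Then $\mu\{F<t\}\le2/N$ for every $F$. Let $\mathcal F_0$ be the union of $N$ independent copies of $S$, and let $L$ be its pointwise minimum. We have $\mathbb P(L(\nu)>t(\nu))\le2^{-N}$, so some realization has $\mu\{L>t\}\le2^{-N}$. For it, $\mu\{F<L\}\le3/N$. ∎

A *sector multiplier* is a smooth function $m$ on $\mathbb R^d\setminus0$, homogeneous of degree zero, such that $\Sigma=\operatorname{supp}m\cap S^{d-1}$ has diameter at most $1/10$.

**Proposition 5.2.** Let $m$ be a sector multiplier and $\beta>0$. There is $\beta'=\beta'(\beta,m,d,q,\delta)>0$ with the following property.

Let $u$ be a wave of mass at most $1$ localized in $B(c_0,\sigma)$. Let $h_1,\dots,h_k\in\mathcal S_c$, with $k\ge0$. Put
$$M=M_{v(c_0),\sigma},\qquad g=m(D_x)\operatorname{off}(u),\qquad W=\min(Mg,Mh_1,\dots,Mh_k).$$
If $\|W\|_q\ge\beta\Lambda$, then there are points $c',c''$ with $\sigma'=|c'-c''|>0$, and waves $u',u''$ of mass at most $1$, such that:

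1. $u'$ and $u''$ have spectra in $\operatorname{spec}u$, and are localized in $B(c',\delta\sigma')$ and $B(c'',\delta\sigma')$ respectively;
2. $(c''-c')/\sigma'$ is within $\delta$ of $\Sigma\cup(-\Sigma)$;
3. $\|\min(|u'|^2,|u''|^2,W)\|_q\ge\beta'\Lambda$.

*Proof.* By (4.3), $\|W\|_q\le\|Mg\|_q\lesssim\Lambda$. Let $\mu$ be the measure associated with $u$ in Section 4.

**Step 1: the splitting.** For $\omega\in\Sigma$ and $s\in\mathbb R$, put $F_{\omega,s}(\xi)=\omega\cdot v(\xi)+s$. These functions are $2$-Lipschitz.

There is a finite subfamily such that for each $F_{\omega,s}$, some member $F$ satisfies $|F|\le|F_{\omega,s}|+1$ on $X$. To obtain it, restrict to $|s|\le\max_X|v|$ and take a net. Apply Lemma 5.1 to the absolute values of this subfamily. We get $\mathcal F_0$, with $\#\mathcal F_0\lesssim\eta^{-2}$, such that the $2$-Lipschitz function $L=\min_{F\in\mathcal F_0}|F|$ satisfies
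$$\mu\{|F_{\omega,s}|+1<L\}\le\eta\qquad(\omega\in\Sigma,\ s\in\mathbb R).\tag{5.1}$$

Let $N_0=1000d$. Let $\chi_j$ be the convolution of $1_{\{L\le N_02^j\}}$ with a standard mollifier supported in $B(0,2^j)$. Then $\chi_j=1$ where $L\le(N_0-2)2^j$, and $\chi_j=0$ where $L>(N_0+2)2^j$. Also $|\partial^\alpha\chi_j|\lesssim_\alpha2^{-j|\alpha|}$, uniformly in $\eta$.

Put $P_j=\varphi(2^{-j}D_x)$. The symbol of $\sum_{j\ge-1}P_j$ is $0$ for $|\xi|\le1/4$ and $1$ for $|\xi|\ge1/2$. Thus $g=\sum_{j\ge-1}m(D_x)P_j|u|^2$. Since $1-\chi_j=\sum_{l\ge j}(\chi_{l+1}-\chi_l)$, we have $g=g^c+g^\infty$, where
$$g^c=\sum_{j\ge-1}m(D_x)P_j\big(\chi_j(D_x)u\cdot\bar u\big),$$
$$g^\infty=\sum_{l\ge-1}m(D_x)\sum_{j=-1}^lP_j\big((\chi_{l+1}-\chi_l)(D_x)u\cdot\bar u\big).$$
These are the compact part and the part at infinity. Only finitely many terms are nonzero.

**Step 2: the part at infinity is small.** For each $l\ge-1$, consider the grid cubes $Q$ of side $2^l$ for which $s_Q=\psi_Q(\chi_{l+1}-\chi_l)$ is not identically zero. Since $L$ is $2$-Lipschitz,
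$$N_02^{l-1}\le L\le N_02^{l+2}\quad\text{on }8Q.\tag{5.2}$$
Hence the cubes $8Q$, over all $l$ together, have bounded overlap.

Write $g^\infty=\sum_Qm(D_x)G_Q$, where
$$G_Q=\sum_{j=-1}^lP_j\big(s_Q(D_x)u\cdot\bar u\big).$$
The output frequency is at most $2^{l+1}$, so only components with $\nu\in8Q$ contribute to the factor $\bar u$. The kernel of $\sum_{j=-1}^lP_j$ has $L^1$ norm $O(1)$. By Hölder's inequality, (4.4) and the definition of $\Lambda$,
$$\|G_Q\|_q\lesssim\Lambda\,\mu(8Q).\tag{5.3}$$

By (4.2) with $R=5\sqrt d\,2^l$, we have $m(D_x)G_Q=m_Q(D)G_Q$, where
$$m_Q(\tau,\xi)=m(\xi)\,\chi\Big(\frac{\tau+v(c_Q)\cdot\xi}{15\sqrt d\,2^l|\xi|}\Big).$$
Each $m_Q$ is a linear change of variables of the single Mikhlin multiplier $m(\xi)\chi(\tau/|\xi|)$. Since $\sum_Q\mu(8Q)\lesssim1$, for $1<s<\infty$ and any functions $H_Q$ we get
$$\Big\|\sum_Q\mu(8Q)\,m_Q(D)H_Q\Big\|_s\le C_s\Big(\sum_Q\mu(8Q)\|H_Q\|_s^s\Big)^{1/s}.\tag{5.4}$$

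Suppose $m_Q(\tau,\xi)\ne0$, and let $F=F_{\xi/|\xi|,\tau/|\xi|}$. Then $|F(c_Q)|\le30\sqrt d\,2^l$. By (5.2),
$$|F|+1\le40\sqrt d\,2^l<L\quad\text{on }8Q.$$
So (5.1) and bounded overlap give $\sum_Q\mu(8Q)|m_Q(\tau,\xi)|^2\lesssim\eta$.

By Plancherel and Cauchy–Schwarz, (5.4) holds for $s=2$ with constant $O(\eta^{1/2})$. Interpolate with $s=(1+q)/2$, and take $H_Q=G_Q/\mu(8Q)$, omitting cubes with $\mu(8Q)=0$. By (5.3),
$$\|g^\infty\|_q\lesssim\eta^{c}\Lambda\qquad\text{for some }c=c(q)>0.$$

Fix $\eta$, depending on $\beta$, so that $\|Mg^\infty\|_q\le\beta\Lambda/2$. Since $W\le Mg^\infty+\min(Mg^c,W)$,
$$\|\min(Mg^c,W)\|_q\ge\beta\Lambda/2.\tag{5.5}$$

**Step 3: the compact part is a sum over separated pairs.** For $j\ge-1$ use the grid of side $\delta2^j/(100d)$, which is at least $\varepsilon$. Let $\mathcal P_j$ be the set of pairs $\pi=(Q,Q')$ such that:

- $\psi_Q\chi_j$ is not identically zero;
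- $2Q-2Q'$ meets the support of $m\,\varphi(2^{-j}\cdot)$;
- $\mu(4Q)>0$ and $\mu(4Q')>0$.

Each cube belongs to $O(1)$ pairs. We have $g^c=\sum_jm(D_x)P_jB_j$, with
$$B_j=\sum_{(Q,Q')\in\mathcal P_j}(\psi_Q\chi_j)(D_x)u\cdot\overline{\psi_{Q'}(D_x)u}.$$

For such a pair, $c_Q-c_{Q'}$ is within $\delta2^j/50$ of a vector with direction in $\Sigma$ and length in $[2^{j-1},2^{j+1}]$. Hence the two factors and the two centres satisfy conclusions 1 and 2, in either order.

Since $\psi_Q\chi_j\not\equiv0$, some $F=F_{\omega,s}\in\mathcal F_0$ satisfies $|F|\le(N_0+10)2^j$ on $4Q\cup4Q'$. By (4.1) and $\operatorname{diam}\Sigma\le1/10$,
$$F(c_Q)-F(c_{Q'})=\omega\cdot(v(c_Q)-v(c_{Q'}))\ge\tfrac25\,2^j.$$
This is where the positivity of $\nabla^2\phi$ is essential. It follows that
$$\tfrac1{10}2^j\le|F|\le(N_0+10)2^j\tag{5.6}$$
throughout at least one of $4Q$ and $4Q'$. Mark one such cube. Let $a_\pi$ be its $\mu$-measure, and let $b_\pi$ be the $\mu$-measure of the other.

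For a given $\nu\in X$ and $F\in\mathcal F_0$, (5.6) holds at $\nu$ for only $O(1)$ values of $j$. Therefore
$$\sum_j\sum_{\pi\in\mathcal P_j}a_\pi\lesssim\#\mathcal F_0\lesssim_\beta1.\tag{5.7}$$

By (4.4), we can write the marked factor as $(Ca_\pi)^{1/2}u'_\pi$ and the other as $(Cb_\pi)^{1/2}u''_\pi$, where $u'_\pi,u''_\pi$ are waves of mass at most $1$. Put $\rho'_\pi=|u'_\pi|^2$ and $\rho''_\pi=|u''_\pi|^2$. Using (4.4) again,
$$|B_j|\lesssim\sum_{\pi\in\mathcal P_j}(a_\pi\rho'_\pi)^{1/2}(b_\pi\rho''_\pi)^{1/2},\qquad\sum_{\pi\in\mathcal P_j}b_\pi\lesssim1,\qquad\sum_{\pi\in\mathcal P_j}b_\pi\rho''_\pi\lesssim M_x|u|^2.\tag{5.8}$$

**Step 4: selecting one pair.** For $0<\gamma<1$ define
$$U=W+M_x|u|^2,\qquad R=\sum_j\sum_{\pi\in\mathcal P_j}a_\pi\rho'_\pi\big(\gamma+1_{\{\rho''_\pi>\gamma W\}}\big).$$
Then $\|U\|_q\lesssim\Lambda$. By (5.7), $\|R\|_q\lesssim_\beta\Lambda$, uniformly in $\gamma$.

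Split the first sum in (5.8) according to whether $\rho''_\pi>\gamma W$, and apply Cauchy–Schwarz to each part. This gives
$$\sum_j|B_j|^2\lesssim UR.$$

By (4.2), $m(D_x)P_jB_j=\Phi(2^{-j}D)B_j$, where
$$\Phi(\tau,\xi)=m(\xi)\varphi(\xi)\chi\big((\tau+v(c_0)\cdot\xi)/(6\sigma)\big).$$
In the coordinates $(\sigma t,x-tv(c_0))$, both $\Phi$ and $M$ are independent of $\sigma$ and $c_0$. Apply (W) with $r=(q+1)/2$ and $w=W^{(q-1)/2}$. By (5.5) and Cauchy–Schwarz,
$$(\beta\Lambda/2)^q\le\int(Mg^c)^rw\lesssim\int(UR)^{r/2}w\le\Big(\int U^rR^{r-1}\Big)^{1/2}\Big(\int RW^{q-1}\Big)^{1/2}.$$

Since $2r-1=q$, Hölder's inequality gives $\int U^rR^{r-1}\lesssim_\beta\Lambda^q$. Hence $\int RW^{q-1}\gtrsim_\beta\Lambda^q$. By (5.7), some pair $\pi$ satisfies
$$\int\rho'_\pi\big(\gamma+1_{\{\rho''_\pi>\gamma W\}}\big)W^{q-1}\ge c_\beta\Lambda^q,$$
with $c_\beta>0$ independent of $\gamma$.

The term with the factor $\gamma$ contributes $O(\gamma\Lambda^q)$, and so does the region $\{\rho'_\pi\le\gamma W\}$. On the remaining region, $W\le\gamma^{-1}\min(\rho'_\pi,\rho''_\pi,W)$. Thus
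$$c_\beta\Lambda^q\le C\gamma\Lambda^q+\gamma^{1-q}\Lambda\,\|\min(\rho'_\pi,\rho''_\pi,W)\|_q^{q-1}.$$
Choosing $\gamma$ small in terms of $c_\beta$ gives conclusion 3. ∎

## 6. Changing the time scale

The pair supplied by Proposition 5.2 evolves on a longer time scale than the original wave. The next lemma transfers maximal functions to that scale.

**Lemma 6.1.** Let $0<\sigma'\le\sigma$, $M=M_{v,\sigma}$ and $M'=M_{v,\sigma'}$. Let $\rho=f+g\ge0$, with $f,g\in\mathcal S_c$ and $\operatorname{spec}f\subset\{|\tau+v\cdot\xi|\le\sigma'|\xi|\}$. Let $0\le h\in L^q$ and $0<\gamma,\theta<1$. Then the sets
$$E_\lambda=\{\rho>\lambda,\ Mh>\lambda,\ M'h\le\theta\lambda\}$$
satisfy
$$\int_0^\infty\lambda^{q-1}|E_\lambda|\,d\lambda\lesssim\gamma\|h\|_q^q+\gamma^{-q}\|g\|_q^q+\theta\gamma^{-q}\|f\|_q^q.$$

*Proof.* After a shear, $v=0$. For a ball $b=\{|t-t_0|<r/\sigma,\ |x-x_0|<r\}$, let $b'\supset b$ be the same set with $\sigma'$ in place of $\sigma$. We claim that
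$$\langle\rho\rangle_{5b}\lesssim\inf_bMg+\inf_{b'}M'f.\tag{6.1}$$

Take $0\le\psi\in\mathcal S_c(\mathbb R^d)$ with $\psi\ge1$ on $B(0,5)$, and put $\psi_r=r^{-d}\psi(\cdot/r)$. Since $\rho\ge0$, the left side of (6.1) is at most a constant times the average of $(\psi_r*_x\rho)(t,x_0)$ over $|t-t_0|<5r/\sigma$.

By the rapid decay of $\psi$, the contribution of $g$ is $O(\inf_bMg)$. The function $\psi_r*_xf$ has spectrum in $\{|\tau|\lesssim\sigma'/r\}$. It is therefore reproduced by convolution in $t$ with a Schwartz kernel at scale $r/\sigma'$, and so contributes $O(\inf_{b'}M'f)$. This proves (6.1).

By Vitali's lemma, there are disjoint balls $b$, each meeting $E_\lambda$, with $\langle h\rangle_b>\lambda$ and $E_\lambda\subset\bigcup5b$. Their radii are bounded because $h\in L^q$.

Balls with $|E_\lambda\cap5b|\le\gamma|5b|$ contribute $O(\gamma|\{Mh>\lambda\}|)$ to $|E_\lambda|$. Every other ball has $\langle\rho\rangle_{5b}>\gamma\lambda$. By (6.1), it satisfies
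$$b\subset\{Mg>c\gamma\lambda\}\qquad\text{or}\qquad b'\subset\{M'f>c\gamma\lambda\}.$$
Balls of the first kind contribute $O(|\{Mg>c\gamma\lambda\}|)$.

For the second kind, apply Vitali's lemma to the $b'$. We get disjoint $b'_i$ whose dilates $5b'_i$ cover all these $b$. Each $5b'_i$ meets $E_\lambda$, so $\langle h\rangle_{5b'_i}\le\theta\lambda$. Hence
$$\sum|b|\le\lambda^{-1}\int_{\bigcup b}h\le\theta\sum_i|5b'_i|\lesssim\theta\,|\{M'f>c\gamma\lambda\}|.$$
Add the three contributions, integrate in $\lambda$, and use the maximal theorem. ∎

## 7. Proof of Theorem 4.1

Since $q<1+1/d$, there is one $\delta_*$ for which Proposition 3.1 holds for all $1\le k\le d$. With a small dimensional constant $c_d$, define
$$\alpha_0=1,\qquad\kappa_k=c_d\delta_*\alpha_k,\qquad\alpha_{k+1}=\alpha_k\kappa_k/4\qquad(0\le k\le d).$$
Choose $\delta$ sufficiently small in terms of these numbers and $d$, and put $\varepsilon=\delta/(200d)$.

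For $0\le k\le d$, a *$k$-flag* consists of a number $\sigma>0$, points $c_0,\dots,c_k$, and waves $u_0,\dots,u_k$ of mass at most $1$, subject to the conditions below. Put $\sigma_0=\sigma$, and for $i\ge1$ put $\sigma_i=|c_i-c_0|$ and $e_i=(c_i-c_0)/\sigma_i$. We require
$$\sigma_i\ge\sigma,\qquad|e_1\wedge\dots\wedge e_k|\ge\alpha_k,\qquad u_i\text{ is localized in }B(c_i,2^k\delta\sigma_i).$$
The empty wedge product is $1$. The *size* of the flag is
$$\Big\|\min_{0\le i\le k}M_{v(c_0),\sigma}|u_i|^2\Big\|_q.$$

**Lemma 7.1.** For each $\beta>0$ there are $\beta'>0$ and $\Lambda_0$, depending only on $\beta,d,q$, with the following property. If $\Lambda\ge\Lambda_0$ and there is a $k$-flag of size at least $\beta\Lambda$, then $k<d$ and there is a $(k+1)$-flag of size at least $\beta'\Lambda$.

*Proof.* Put $M=M_{v(c_0),\sigma}$ and $\rho_i=|u_i|^2$. Rotations preserve the hypotheses of Section 4 and the value of $\Lambda$. So we may assume that $e_1,\dots,e_k$ span $\mathbb R^k\times\{0\}$. Write $\xi=(\xi',\xi'')\in\mathbb R^k\times\mathbb R^{d-k}$.

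For $k<d$, fix a finite family $\mathcal M_k$ of sector multipliers, depending only on $d,q,k$. Choose them supported in $\{|\xi''|\ge\kappa_k|\xi|/2\}$, with sum $1$ on $\{|\xi''|\ge\kappa_k|\xi|\}$. Let $\mathcal M_d$ be empty. For $m\in\mathcal M_k$ put
$$g^m=m(D_x)\operatorname{off}(u_0),\qquad W_m=\min(Mg^m,M\rho_1,\dots,M\rho_k).$$

**Step 1: some $W_m$ is large.** Write $\rho_i=f_i+g_i$, where
$$g_0=\operatorname{dg}(u_0)+\sum_{m\in\mathcal M_k}g^m,\qquad g_i=\operatorname{dg}(u_i)\quad(i\ge1).$$
We claim that
$$(\beta\Lambda)^q\lesssim\Lambda^{\frac{qk}{k+1}}\Big(1+\sum_{m\in\mathcal M_k}\|W_m\|_q^{\frac q{k+1}}\Big).\tag{7.1}$$
For $k=0$ we have $f_0=0$, and (7.1) follows from the triangle inequality and (4.3).

For $k\ge1$, introduce the frequency coordinates
$$\zeta_i=\frac{\tau+v(c_i)\cdot\xi}{\sigma_i}\quad(0\le i\le k),\qquad(\zeta_{k+1},\dots,\zeta_d)=\xi''.$$
For $1\le i\le k$, (4.1) gives $\zeta_i=(\sigma/\sigma_i)\zeta_0+\tilde e_i\cdot\xi$ with $|\tilde e_i-e_i|\le\varepsilon$. So the linear map $(\zeta_0,\xi)\mapsto\zeta$ has entries bounded by $2$ and determinant of modulus at least $\alpha_k/2$.

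This has two consequences. First, $|\xi|\le C_d\alpha_k^{-1}|\zeta|$. Second, the cube maximal operator in the coordinates dual to $\zeta$ is pointwise comparable to $M$, with constants depending only on $d,q$.

Take $A_0=\{0,k+1,\dots,d\}$ and $A_i=\{i\}$ for $1\le i\le k$. By (4.2), $|\zeta_i|\le3\cdot2^k\delta|\xi|$ on $\operatorname{spec}f_i$. On $\operatorname{spec}f_0$ we also have $|\xi''|\le\kappa_k|\xi|$. Thus, with $c_d\le1/(2C_d)$ and $\delta$ small,
$$|\zeta_{A_i}|\le2\kappa_k|\xi|\le\delta_*|\zeta|\quad\text{on }\operatorname{spec}f_i.$$

Proposition 3.1 applies, and its left side is at least a constant times $(\beta\Lambda)^q$. By Hölder's inequality and (4.3), the terms on the right that contain some $\operatorname{dg}(u_i)$ are $O(\Lambda^{qk/(k+1)})$. For the other terms use
$$Mg^m\prod_{i\ge1}M\rho_i\le W_m\Big(Mg^m+\sum_{i\ge1}M\rho_i\Big)^k$$
and Hölder's inequality. This proves (7.1).

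If $\Lambda_0$ is large, (7.1) forces $\mathcal M_k$ to be nonempty, so $k<d$. It also gives $\|W_m\|_q\gtrsim_\beta\Lambda$ for some $m$. Proposition 5.2, applied to $u_0$, now supplies $c',c'',\sigma',u',u''$ with
$$\|\min(|u'|^2,|u''|^2,M\rho_1,\dots,M\rho_k)\|_q\gtrsim_\beta\Lambda.\tag{7.2}$$

**Step 2: the new flag.** Take the number $\sigma'$, the points $c',c_1,\dots,c_k,c''$, and the waves $u',u_1,\dots,u_k,u''$.

The waves $u',u''$ are nonzero, so the balls $B(c',\delta\sigma')$ and $B(c'',\delta\sigma')$ both meet $B(c_0,2^k\delta\sigma)$. Hence
$$\sigma'\le2^{k+2}\delta\sigma,\qquad|c'-c_0|\le2^{k+1}\delta\sigma.$$
For $1\le i\le k$ it follows that $|c_i-c'|\ge\sigma_i/2\ge\sigma'$. In particular, $u_i$ is localized in $B(c_i,2^{k+1}\delta|c_i-c'|)$.

The unit vectors $e_1,\dots,e_k$ change by $O_d(\delta)$. The new unit vector $(c''-c')/\sigma'$ has distance at least $\kappa_k/2-\delta$ from $\mathbb R^k\times\{0\}$. So the new wedge product has modulus at least $\alpha_k\kappa_k/2-O_d(\delta)\ge\alpha_{k+1}$. We have a $(k+1)$-flag.

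**Step 3: its size.** Let $\mathfrak s$ be the size of the new flag. Since $|v(c')-v(c_0)|\le\sigma$, we may replace $M$ in (7.2) by the comparable operator $M_{v(c'),\sigma}$. By (4.2),
$$\operatorname{spec}\operatorname{off}(u')\subset\{|\tau+v(c')\cdot\xi|\le\sigma'|\xi|\}.$$

For each $1\le i\le k$, apply Lemma 6.1 with $f=\operatorname{off}(u')$, $g=\operatorname{dg}(u')$ and $h=\rho_i$. Suppose the minimum in (7.2) exceeds $\lambda$ at some point. Then either the point lies in one of the $k$ sets $E_\lambda$, or the minimum defining $\mathfrak s$ exceeds $\theta\lambda$ there. Integrating in $\lambda$ and using (4.3),
$$c_\beta\Lambda^q\le\theta^{-q}\mathfrak s^q+C\big(\gamma\Lambda^q+\gamma^{-q}+\theta\gamma^{-q}\Lambda^q\big).$$
Choose $\gamma$ small, then $\theta$ small, then $\Lambda_0$ large. We obtain $\mathfrak s\ge\beta'\Lambda$. ∎

To prove Theorem 4.1, take a wave $u_0$ of mass $1$ with $\||u_0|^2\|_q\ge\Lambda/2$. With $c_0=0$ and $\sigma$ large, it forms a $0$-flag of size at least $\Lambda/2$.

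Suppose $\Lambda$ exceeds a sufficiently large constant depending only on $d,q$. Then $d$ applications of Lemma 7.1 produce a $d$-flag of size at least $c(d,q)\Lambda$. One more application gives $d<d$, a contradiction. ∎

## 8. Proofs of Theorems A, B and C

The case $p=2$ follows from Plancherel's theorem, so assume $p>2$.

Theorem 4.1 remains true when $X$ is $s$-separated and
$$\operatorname{spec}u_\nu\subset\{|\xi-\nu|\le B,\ |\tau+\phi(\xi)|\le B\},\tag{8.1}$$
with a constant depending also on $s>0$ and $B\ge1$. To see this, replace $(\tau,\xi)$ by $(\tau/R^2,\xi/R)$ and $\phi$ by $R^{-2}\phi(R\,\cdot)$, where $R=B/\varepsilon$. This preserves the Hessian condition. Then split $X/R$ into boundedly many $1$-separated sets.

**Proof of Theorem A.** Near any point of $S$, an affine change of variables turns $S$ into a graph $\tau=-|\xi|^2/2-e(\xi)$, where $e$ and its first two derivatives vanish at $0$. For small $r$, the function
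$$\phi(\xi)=|\xi|^2/2+\chi(\xi/r)e(\xi)$$
satisfies $\|\nabla^2\phi-I\|\le\varepsilon$ everywhere. By compactness and the triangle inequality, it suffices to treat the points $\omega$ in the patch $|\xi|\le r/2$.

If $h$ is bounded below, the number of terms is bounded. For small $h$, replace $(\tau,\xi)$ by $(\tau/h^2,\xi/h)$. This gives (8.1), with separation and thickness independent of $h$. ∎

**Proof of Theorem B.** For part 1, by density let $f=\sum_{\nu\in X}a_\nu e^{i\nu\cdot x}$, with $X$ a finite subset of the dual lattice. Fix $\Psi\in\mathcal S_c$ with spectrum in the unit ball and $|\Psi|\ge1$ on $[0,2]\times B(0,1)$. For large $R$, the functions
$$u_\nu=a_\nu e^{i(\nu\cdot x-t|\nu|^2/2)}\Psi(t,x/R)$$
satisfy (8.1) with $\phi=|\xi|^2/2$ and $B=2$. By periodicity,
$$R^{d/p}\|e^{it\Delta/2}f\|_{L^p([0,2]\times\mathbb T)}\lesssim\Big\|\sum_\nu u_\nu\Big\|_p\lesssim R^{d/p}\Big(\sum_\nu|a_\nu|^2\Big)^{1/2}.$$

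For part 2, let $f=\sum_{|\nu|=\lambda}a_\nu e^{i\nu\cdot x}$ with $\lambda>0$. Fix a nonzero $\Psi\in\mathcal S_c(\mathbb R^d)$ with spectrum in the unit ball. For small $h$, apply Theorem A with $S=S^{d-1}$ to the functions $a_\nu e^{i\nu\cdot y/\lambda}\Psi(h^2y)$. Divide by $\|\Psi(h^2\cdot)\|_p$ and let $h\to0$. The left side tends to $\langle|f|^p\rangle_{\mathbb T}^{1/p}$. ∎

**Proof of Theorem C.** Let $Y_0$ be the closure of $C(\mathbb T^{1+d})$ in the norm
$$\|a\|_Y=\sup_{\|u_0\|_2=1}\|a\,e^{it\Delta}u_0\|_{L^2(\mathbb T^{1+d})}.$$
We use the following case of [BZh, Theorem 1.8].

> Let $V\in L^s(\mathbb T^d)\cap Y_0$ be real, with $s>\max(1,d/2)$. Let $a\in Y_0\setminus\{0\}$ be supported in $(-\pi,\pi)\times\mathbb T^d$. Then $\|u_0\|_2\le C\|a\,e^{-it(-\Delta+V)}u_0\|_{L^2((-\pi,\pi)\times\mathbb T^d)}$ for all $u_0\in L^2(\mathbb T^d)$.

We may assume $2(d+1)<s<\infty$. Define $p$ by $1/p+1/s=1/2$. Then $2<p<2(d+1)/d$. Theorem B and Hölder's inequality give $\|a\|_Y\lesssim\|a\|_{L^s}$. Continuous functions are dense in $L^s$, so $L^s(\mathbb T^{1+d})\subset Y_0$. In particular, this proves [BZh, Conjecture 1.9], which asserts that $L^\infty\subset Y_0$.

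After shrinking $\Omega$ and translating in time, assume $\Omega\subset[-1,1]\times\mathbb T^d$. Both $V$ and $a=1_\Omega$ belong to $Y_0$, and the criterion gives (1.1). ∎

## References

- [AM] N. Anantharaman, F. Macià, Semiclassical measures for the Schrödinger equation on the torus, *J. Eur. Math. Soc.* 16 (2014).
- [B1] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *Geom. Funct. Anal.* 3 (1993).
- [B2] J. Bourgain, Eigenfunction bounds for the Laplacian on the $n$-torus, *Int. Math. Res. Not.* (1993).
- [B3] J. Bourgain, Moment inequalities for trigonometric polynomials with spectrum in curved hypersurfaces, *Israel J. Math.* 193 (2013).
- [B4] J. Bourgain, On the control problem for Schrödinger operators on tori, in *Geometric Aspects of Functional Analysis*, Springer, 2014.
- [BBZ] J. Bourgain, N. Burq, M. Zworski, Control for Schrödinger operators on 2-tori: rough potentials, *J. Eur. Math. Soc.* 15 (2013).
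- [BD] J. Bourgain, C. Demeter, The proof of the $\ell^2$ decoupling conjecture, *Ann. of Math.* 182 (2015).
- [BG] J. Bourgain, L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, *Geom. Funct. Anal.* 21 (2011).
- [Bu] D. Burkholder, Martingale transforms, *Ann. Math. Statist.* 37 (1966).
- [BZh] N. Burq, H. Zhu, Observability of Schrödinger propagators on tori in rough settings, arXiv:2509.23965.
- [BZ1] N. Burq, M. Zworski, Control for Schrödinger operators on tori, *Math. Res. Lett.* 19 (2012).
- [BZ2] N. Burq, M. Zworski, Rough controls for Schrödinger operators on 2-tori, *Ann. H. Lebesgue* 2 (2019).
- [CFM] V. Chabu, C. Fermanian-Kammerer, F. Macià, Wigner measures and effective mass theorems, arXiv preprint, March 2018.
- [CJMW] Y. Cheng, Z. Jiang, K. Munagala, K. Wang, Group fairness in committee selection, *ACM Trans. Econ. Comput.* 8 (2020).
- [CR] R. Coifman, R. Rochberg, Another characterization of BMO, *Proc. Amer. Math. Soc.* 79 (1980).
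- [C] B. Connes, Sur les coefficients des séries trigonométriques convergentes sphériquement, *C. R. Acad. Sci. Paris* 283 (1976).
- [DFGGL] Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.
- [Du] J. Du, Parabola decoupling inequalities with constant loss, arXiv:2612.14426.
- [GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988).
- [GMW] L. Guth, D. Maldague, H. Wang, Improved decoupling for the parabola, *J. Eur. Math. Soc.* 26 (2024).
- [HK] S. Herr, B. Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$, *Forum Math. Pi* 12 (2024).
- [JMW] Z. Jiang, K. Munagala, K. Wang, Approximately stable committee selection, *STOC* 2020.
- [K] D. Kurtz, Littlewood–Paley and multiplier theorems on weighted $L^p$ spaces, *Trans. Amer. Math. Soc.* 259 (1980).
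- [L] M. Lewko, A bilinear approach to the finite field restriction problem, II, arXiv:2606.22882.
- [M] S. Müller, Rank-one convexity implies quasiconvexity on diagonal matrices, *Int. Math. Res. Not.* (1999).
- [WX] M. Wang, Y. Xiong, Strichartz estimates on two-dimensional irrational tori, arXiv:2610.09689.
- [Z1] A. Zygmund, A Cantor–Lebesgue theorem for double trigonometric series, *Studia Math.* 43 (1972).
- [Z2] A. Zygmund, On Fourier coefficients and transforms of functions of two variables, *Studia Math.* 50 (1974).
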